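\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Qb}{\overline{\mathbb{Q}}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\bM}{\mathbf{M}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Supp}{Supp}

\begin{document}
\title{On the Subspace Theorem for the values of Mahler functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Guo, Wu and Wen showed that a Mahler function of the first order with enough nonzero Hankel determinants takes values of irrationality exponent $2$ at the points $1/b$. We prove a version for linear forms in several variables and for equations of any order. Let $\alpha$ be an algebraic number with $0<|\alpha|<1$ whose norm is not $\pm1$. Then Schmidt's Subspace Theorem in $n$ variables holds for coefficients in the field of $k$-Mahler values at $\alpha$ if and only if every power of $\alpha$ has degree at least $n$. No hypothesis on Hankel determinants is needed. We also extend the theorem of Guo, Wu and Wen to all real points $\alpha$ of this kind, and we obtain optimal bounds for a single linear form when $1/\alpha$ is a Pisot unit or a Salem number.
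\end{abstract}

\maketitle

\section{Introduction}

The \emph{irrationality exponent} $\mu(\xi)$ of a real irrational number $\xi$ is the least upper bound of those $\mu$ for which $|\xi-p/q|<q^{-\mu}$ holds for infinitely many fractions $p/q$. More generally, $w_j(\xi)$ is the least upper bound of those $w$ for which $0<|P(\xi)|<H(P)^{-w}$ holds for infinitely many $P\in\Z[z]$ of degree at most $j$. Here $H(P)$ is the largest modulus of a coefficient. Thus $\mu=w_1+1$, and $w_j(\xi)\ge j$ for real transcendental $\xi$.

We say that a subfield $\bM$ of $\mathbb{C}$ has the \emph{property $(S_n)$} if the following holds. For any linearly independent linear forms $L_1,\dots,L_n$ in $n$ variables with coefficients in $\bM$, and any $\varepsilon>0$, the nonzero solutions $\bx\in\Z^n$ of
\[
|L_1(\bx)\cdots L_n(\bx)|\le\|\bx\|^{-\varepsilon}
\]
lie in finitely many proper subspaces of $\Q^n$. Schmidt's Subspace Theorem \cite{S80} says that $\Qb$ has this property for all $n$. The property implies (see Lemma \ref{lem:form}) that, for $j\le n$ and for $\xi_1,\dots,\xi_j\in\bM$ linearly independent over $\Q$,
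\begin{equation}\label{eq:form}
|x_1\xi_1+\dots+x_j\xi_j|\ge\|\bx\|^{-(j-1)-\varepsilon}\quad\text{for all but finitely many }\bx\in\Z^j .
\end{equation}
In particular $w_j(\xi)=j$ for all $j<n$ and all real transcendental $\xi\in\bM$.

Let $k\ge2$. A series $f\in\Qb[[z]]$ is a \emph{$k$-Mahler function} if $f(z),f(z^k),f(z^{k^2}),\dots$ are linearly dependent over $\Qb(z)$. Such a series has its coefficients in a number field and is meromorphic in the unit disc (see \cite{AF26}). For an algebraic number $\alpha$ with $0<|\alpha|<1$, the finite values $f(\alpha)$ form a ring containing $\Qb$. We write $\bM_{k,\alpha}$ for its field of fractions.

In 2011, Bugeaud \cite{B11} deduced from the Hankel determinants of \cite{APWW98} that the Thue--Morse numbers have irrationality exponent $2$. Guo, Wu and Wen \cite{GWW14} treated the equations $f(z)=A(z)/B(z)+C(z)f(z^k)$. Assuming that the Hankel determinants $H_{n_i}(f)$ and $H_{n_i+1}(f)$ are nonzero along a sequence $(n_i)$, they obtained $\mu(f(1/b))\le 2k$, and $\mu(f(1/b))=2$ if $n_{i+1}/n_i\to1$. Bugeaud, Han, Wen and Yao \cite{BHWY16} made the hypotheses precise and proved the bound $(1+\rho)\min\{\rho^2,k\}$, where $\rho=\limsup n_{i+1}/n_i$. When $(n_i)$ lists all nonzero determinants, the exact value is $1+\rho$. This is due to Badziahin \cite{Ba19} for homogeneous equations and to Rajchert \cite{R24} for inhomogeneous ones.

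Less is known for linear forms and for other points. V\"a\"an\"anen and Wu \cite{VW16} gave explicit measures for certain pairs of functions at rational points with a small numerator. At a general algebraic point, elimination theory gives \eqref{eq:form} with an unspecified exponent; see Nishioka \cite[Chapter 4]{N96} and, in full generality, Adamczewski and Faverjon \cite{AF26}. Li and Hong \cite{LH26} recently proved a weighted subspace theorem for a different class of numbers, given by very lacunary series at a rational point.

\subsection{The main result}
Put
\[
\delta(\alpha)=\min_{N\ge1}\,[\Q(\alpha^N):\Q].
\]
The \emph{norm} of $\alpha$ means its norm from $\Q(\alpha)$ to $\Q$.

\begin{theorem}\label{thm:main}
Let $k,n\ge2$, and let $\alpha$ be an algebraic number with $0<|\alpha|<1$ whose norm is not $\pm1$. Then $\bM_{k,\alpha}$ has the property $(S_n)$ if and only if $n\le\delta(\alpha)$. In particular,
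\[
w_j(\xi)=j\qquad(1\le j<\delta(\alpha))
\]
for every real transcendental $\xi\in\bM_{k,\alpha}$.
\end{theorem}

So, at these points, a hypothesis on Hankel determinants is needed for the exponent $2$ only when $\delta(\alpha)=1$. The same method covers that case. For $f=\sum f_jz^j$, let $H_n(f)=\det(f_{i+j})_{0\le i,j<n}$.

\begin{theorem}\label{thm:hankel}
Let $f\in\Q[[z]]$ satisfy $f(z)=a(z)+c(z)f(z^k)$ with $a,c\in\Q(z)$. Suppose that $H_{n_i}(f)\ne0$ for an increasing sequence $(n_i)$, and put $\rho=\limsup n_{i+1}/n_i$. Let $\alpha$ be a real algebraic number with $0<|\alpha|<1$ whose norm is not $\pm1$. If $f(\alpha)$ is finite and irrational, then $\mu(f(\alpha))\le1+\rho$.
\end{theorem}

\begin{remark}
The condition on the norm cannot be dropped from either theorem. All Hankel determinants of $T(z)=\prod_{j\ge0}(1-z^{2^j})$ are nonzero \cite{APWW98}. Take $\alpha=\sqrt2-1$, so that $\delta(\alpha)=2$, and write $(1+\sqrt2)^n=a_n+b_n\sqrt2$. The identity $(1+z)T(z)=\prod_{j\ge1}(1-z^{2^j})/(1+z^{2^j})$ gives
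\[
T(\alpha)=\frac12\prod_{j\ge1}\frac{\sqrt2\,b_{2^j}}{a_{2^j}} .
\]
Let $m$ be even. Since $b_{2n}=2a_nb_n$, stopping at $j=m$ gives a rational number whose denominator divides $a_{2^m}\le\alpha^{-2^m}$. The error is nonzero and $O(\alpha^{2^{m+2}})$. Hence $\mu(T(\sqrt2-1))\ge4$.
\end{remark}

We do not determine the range of $(S_n)$ when the norm is $\pm1$. For the two most familiar classes of units we prove the following.

\begin{theorem}\label{thm:units}
Let $1/\alpha$ be a Pisot unit of degree at least $n+1$, or a Salem number of degree at least $2n$. Then \eqref{eq:form} holds, with $j=n$, for all $\xi_1,\dots,\xi_n\in\bM_{k,\alpha}$ which are linearly independent over $\Qb$.
\end{theorem}

\subsection{The regular paperfolding sequence}
The generating function $f$ of the regular paperfolding sequence satisfies $f(z)=1/(1-z^4)+zf(z^2)$.

\begin{corollary}
Let $\alpha$ be a real algebraic number with $0<|\alpha|<1$ whose norm is not $\pm1$. Then $\mu(f(\alpha))=2$, and $w_j(f(\alpha))=j$ for all $j<\delta(\alpha)$.
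\end{corollary}

\begin{proof}
By \cite{GWW14}, $H_{10i+1}(f)\ne0$ for all $i$. So $f$ is not rational, and $f(\alpha)$ is transcendental by (A) below. Apply Theorems \ref{thm:main} and \ref{thm:hankel}.
\end{proof}

For example, $w_j(f(3^{1/d}-1))=j$ whenever $1\le j<d$.

Several ideas in the proofs are borrowed. The use of the Subspace Theorem on monomials in $S$-units follows Corvaja and Zannier \cite{CZ02}, and the choice of bases in Lemma \ref{lem:rel} is that of Levin \cite{L19}. Coefficients of small height are absorbed by Steinmetz's device for moving targets, as in \cite{RV97}. Filtrations and slopes are used as by Faltings and W\"ustholz \cite{FW94}, and the destabilizing subspace is differentiated as in the Grauert--M\"ulich theorem.

Section 2 fixes the notation. In Section 3 we attach to a Mahler value one ``formal conjugate'' for each conjugate of $\alpha$. We show that these are independent, and that the destabilizing subspace which they define is rational when $n\le\delta(\alpha)$. In Section 4 we pass to integer points and prove the theorems.

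\section{Preliminaries}

We rely on the following two results.

\smallskip
(A) \cite[Corollaire 1.5]{AF17}. Let $F(z)=A(z)F(z^k)$, where $A\in\mathrm{GL}_d(\Qb(z))$ and the entries of $F$ are convergent series in $\Qb[[z]]$, linearly independent over $\Qb(z)$. Let $\beta$ be algebraic, $0<|\beta|<1$. If no $\beta^{k^m}$, $m\ge0$, is a pole of $A$ or $A^{-1}$, then the entries of $F(\beta)$ are linearly independent over $\Qb$.

\smallskip
(B) \cite[Theorem 7.2.2]{BG06}. Let $S$ be a finite set of places of a number field $K$, let $n_v=[K_v:\Q_v]/[K:\Q]$, and let $h$ be the absolute logarithmic projective height. For $v\in S$ let $L_{v,1},\dots,L_{v,N}$ be independent linear forms on $K^N$. For $\varepsilon>0$, the points $y\in K^N\setminus\{0\}$ with
$\sum_{v\in S}n_v\sum_j\log(|y|_v/|L_{v,j}(y)|_v)>(N+\varepsilon)h(y)$
lie in finitely many proper subspaces.

\smallskip
Call $(F,\beta)$ a \emph{regular pair} if $F\in\Q[[z]]^d$ converges for $|z|\le|\beta|$ and $F(z)=A(z)F(z^k)$, where $A\in\mathrm{GL}_d(\Q(z))$ and $A,A^{-1}$ have no pole in $0<|z|\le|\beta|$.

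\begin{lemma}\label{lem:red}
Given finitely many values $f(\alpha)$ of $k$-Mahler functions, there is a regular pair $(F,\beta)$ such that they are $\Qb$-linear combinations of the entries of $F(\beta)$. One can take for $\beta$ a power of $\alpha$ of degree $\delta(\alpha)$.
\end{lemma}

\begin{proof}
The series $f(z^{k^j})$ and their Galois conjugates span a finite-dimensional space over $\Qb(z)$. It has a basis $F\in\Q[[z]]^d$, and $(F,\beta)$ is a regular pair for $\beta=\alpha^{k^m}$ with $m$ large. Write $f(z)=c(z)F(z^{k^m})$ with a row $c$ of rational functions. A pole of $c$ at $\alpha$ would give a linear relation between the entries of $F(\beta)$, contrary to (A). Hence $f(\alpha)=c(\alpha)F(\beta)$.

Choose $N$ such that $\beta^N$ has degree $\delta(\alpha)$, and write $F(z)=\sum_{j<N}z^jF_j(z^N)$. Since $F(\zeta z)=A(\zeta z)F(\zeta^kz^k)$ for $\zeta^N=1$, the entries of the $F(\zeta z)$, and therefore those of the $F_j$, are $k$-Mahler functions. Apply the first step to their values at $\beta^N$.
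\end{proof}

Until the proofs of the theorems, we fix a regular pair $(F,\alpha)$ and a sequence of positive integers $m_i\to\infty$. The letter $\beta$ now denotes a conjugate of $\alpha$.

\begin{itemize}
\item $K\subset\mathbb{C}$ is a Galois number field containing $\alpha$, with group $G$. We index its archimedean absolute values by $\tau\in G$, putting $|y|_\tau=|\tau^{-1}y|$ and $n_\tau=1/|G|$. A complex place is thus listed twice. The set $S$ consists of these and of the finite places at which some $\beta$ is not a unit.

\item $\Gamma$ is the multiplicative group generated by the $\beta$. We put $X=\Gamma\otimes\mathbb{R}$ and $X_\Q=\Gamma\otimes\Q$, written additively, and $e_\beta=\beta\otimes1$. For $v\in S$, the map $-\log|\cdot|_v$ defines a linear form $\nu_v\in X^*$, and
\begin{equation}\label{eq:prod}
\sum_{v\in S}n_v\nu_v=0 .
\end{equation}
By Dirichlet's $S$-unit theorem, $\|a\|=\sum_vn_v\max\{0,\nu_v(a)\}$ is a norm on $X$. It is $G$-invariant. If the norm of $\alpha$ is not $\pm1$, then $\log|N_{K/\Q}(\cdot)|$ has the same nonzero value on all $e_\beta$. So in this case \emph{the $e_\beta$ lie in an open half-space}.

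\item We fix a nonprincipal ultrafilter on the indices $i$ and take all limits in $i$ along it. Let $\LL$ be the field of sequences $y=(y_i)$ in $K$ with $h(1,y_i)=O(k^{m_i})$, modulo the ultrafilter. The group $G$ acts on $\LL$, and $K$ is algebraically closed in $\LL$. For a nonzero element or vector $y$ over $\LL$, put
\[
v(y)=-\lim_i k^{-m_i}\log|y_i|_v,\qquad h(y)=\lim_i k^{-m_i}h(y_i).
\]
Each $v$ is a valuation of $\LL$, trivial on $K$. For $\tau\in G$ we denote it by $v_\tau$.

\item For $a=\gamma\otimes N^{-1}\in X_\Q$, let $t^a=(\gamma^{\lfloor k^{m_i}/N\rfloor})_i$. Up to factors in $K^\times$, which will not matter, this depends only on $a$, and $t^at^b=t^{a+b}$. We have $v(t^a)=\nu_v(a)$. By the Skolem--Mahler--Lech theorem the $t^a$ are linearly independent over $K$. Let $\cO=\bigoplus_aKt^a$, and let $\cK$ be its field of fractions. For a lattice $\Lambda\subset X_\Q$, the elements with support in $\Lambda$ form a Laurent polynomial ring $\cO_\Lambda$. Every $\nu\in X^*$ defines a valuation of $\cK$ by $\ord_\nu c=\min\nu(\Supp c)$ for $c\in\cO$.

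\item Let $U_m(z)=A(z)A(z^k)\cdots A(z^{k^{m-1}})$, so that $F(\alpha)=U_m(\alpha)F(\alpha^{k^m})$. For $l\ge0$ put
\[
t_{\beta,l}=(\beta^{k^{m_i-l}})_i\in K^\times t^{e_\beta/k^l},\qquad U_{\beta,l}=(U_{m_i-l}(\beta))_i\in\mathrm{GL}_d(\LL).
\]
Let $u_l$ be the list of the entries of all $U_{\beta,l}$. Then
\begin{equation}\label{eq:level}
h(1,u_l)=O(k^{-l}),\qquad U_{\beta,l}=U_{\beta,l+1}A(t_{\beta,l+1}).
\end{equation}
Implied constants never depend on $l$.

\item By \eqref{eq:level}, the field $E=\cK(u_l)$ does not depend on $l$. Neither does the $\cK$-span $W_D$ of the monomials of degree at most $D$ in $u_l$. For large $D$, $\dim W_D$ is a polynomial in $D$ whose degree is the transcendence degree of $E/\cK$. A \emph{basis of level $l$} of $W_D$ is a basis chosen among these monomials.

\item An element of $\cK$ depending on $l$ is \emph{small} if it is a quotient of two elements of $\cO$ supported within distance $O(k^{-l})$ of $0$. Smallness is preserved by a bounded number of field operations. A nonzero small element $c$ has $\ord_\nu c=O(k^{-l})$.

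\item A \emph{filtration} of a finite-dimensional vector space is a real function $w$ on the nonzero vectors for which all sets $\{w\ge c\}\cup\{0\}$ are subspaces. It has \emph{adapted} bases $(y_j)$, that is, bases with $w(\sum\lambda_jy_j)=\min\{w(y_j):\lambda_j\ne0\}$. Any two filtrations have a common adapted basis. The \emph{degree} is the largest total weight of a basis, attained by the adapted ones. The \emph{slope} is the degree divided by the dimension. Subspaces and quotients inherit filtrations, and degrees add in exact sequences. A spanning set with assigned weights \emph{generates} the filtration in which $\{w\ge c\}$ is spanned by the members of weight at least $c$. By the greedy algorithm, some basis taken from this set has total assigned weight equal to the degree.
\end{itemize}

\section{Formal conjugates}

In this section we extend the valuations $\ord_\nu$ to $E$ and study the formal conjugates of $F(\alpha)$ in the completions. For a finite family $B$ in $\LL^\times$, let $\bar v(B)$ be the mean of $v$ over $B$.

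\begin{lemma}\label{lem:sst}
Let $w\in\LL^n$ be nonzero and $\cB\subset X_\Q$ finite and nonempty. Let $\cV$ be the $K$-span of the $t^aw_j$ with $a\in\cB$. For any bases $B_v$ of $\cV$,
\[
\sum_{v\in S}n_v\big(\bar v(B_v)-v(w)\big)\le h(w).
\]
\end{lemma}

\begin{proof}
Let $y$ be a vector whose entries form a basis of $\cV$. Along the ultrafilter, $y_i$ avoids any finite union of proper subspaces. So (B) gives $\sum n_v(\bar v(B_v)-v(y))\le h(y)$; at a complex place we use the better of the two bases. Now $v(y)=v(w)+\min\nu_v(\cB)$ and $h(y)=h(w)-\sum n_v\min\nu_v(\cB)$.
\end{proof}

\begin{lemma}\label{lem:rel}
Suppose that the $\cK$-linear relations between the entries of a nonzero $w\in\LL^n$ form a line. Then this line has a generator $c\in\cO^n$ supported within distance $(n-1)h(w)$ of $0$.
\end{lemma}

\begin{proof}
Take a generator $c$ with coprime entries in some $\cO_\Lambda$, and let $\Supp c$ be the union of their supports. We may assume $0\in\Supp c$. Let $\cB$ be a large box in $\Lambda$ and $\cB'=\{b:b+\Supp c\subset\cB\}$. The relations supported in $\cB$ have the $K$-basis $t^bc$, $b\in\cB'$. Thus $\dim\cV=n|\cB|-|\cB'|$.

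For $v\in S$, order the pairs $(a,j)$ totally, compatibly with $\nu_v(a)$ and with translations in $a$. Let $(a_v,j_v)$ be the first pair occurring in $c$. Removing the elements $t^{b+a_v}w_{j_v}$, $b\in\cB'$, from the spanning family leaves a basis of $\cV$. By Lemma \ref{lem:sst} and \eqref{eq:prod},
\[
-|\cB'|\sum_vn_v\nu_v(a_v)\le(n|\cB|-|\cB'|)\,h(w).
\]
For $a\in\Supp c$ we have $-\nu_v(a_v)\ge\max\{0,-\nu_v(a)\}$, so the left side is at least $|\cB'|\,\|a\|$. Finally, $|\cB'|/|\cB|\to1$ as the box grows.
\end{proof}

In particular, \emph{every monomial of degree at most $D$ in $u_l$ has small coordinates in a basis of level $l$ of $W_D$}.

\begin{lemma}\label{lem:reg}
The field $\cK$ is algebraically closed in $E$.
\end{lemma}

\begin{proof}
Let $\theta\in E$ be algebraic over $\cK$. For each $l$ write $E=\cK(y_0,\dots,y_s)$, where $y_1,\dots,y_s$ is a transcendence basis taken from $u_l$ and $y_0$ is an integer combination of the entries of $u_l$. Let $P$ be the irreducible polynomial relating the $y_j$. Its degree is less than a constant $N$, because $y_j\in W_1$ and $\dim W_D=O(D^s)$. By Lemma \ref{lem:rel} we may take its coefficients in $\cO$, supported within $O(k^{-l})$ of $0$.

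Let $\cK_l$ be the splitting field of $p(Y)=P(Y,Y^N,\dots,Y^{N^s})$ over $\cK$. Every factor of $P$ over $\overline{\cK}$ is proportional to a polynomial over $\cK_l$. Hence $\cK_l(y_0,\dots,y_s)$ is the function field of an absolutely irreducible hypersurface over $\cK_l$, and so $\theta\in\cK_l$.

Choose $\Lambda$ such that the minimal polynomial of $\theta$ is defined over the fraction field of $\cO_\Lambda$. Suppose that a prime $\pi$ of $\cO_\Lambda$ ramifies in its splitting field. Given $l$, choose $\Lambda'\supset\Lambda$ such that $p\in\cO_{\Lambda'}[Y]$ and such that $\theta$ and its conjugates lie in the splitting field of $p$ over the fraction field of $\cO_{\Lambda'}$. As $\cO_{\Lambda'}$ is \'etale over $\cO_\Lambda$, the element $\pi$ is squarefree in $\cO_{\Lambda'}$, and all its prime factors ramify in this last splitting field. Therefore $\pi$ divides the product of the leading coefficient and the discriminant of the squarefree part of $p$. Newton polytopes add under multiplication, so $\Supp\pi$ has diameter $O(k^{-l})$. Since $l$ is arbitrary, $\pi$ is a unit, which is absurd.

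By the purity of the branch locus, $\theta$ thus belongs to an \'etale cover of the torus $\operatorname{Spec}\cO_\Lambda$. Over $\Qb$, such a cover is split by extracting roots of the coordinates. Hence $\theta\in\cK\Qb$. Since $\LL$ and $\Qb$ are linearly disjoint over $K$, we get $\theta\in\cK$.
\end{proof}

\begin{proposition}\label{prop:val}
Each $\ord_\nu$ extends to a valuation of $E$ such that, for every $D$ and every basis $(b_j)$ of level $l$ of $W_D$,
\begin{equation}\label{eq:orth}
\ord_\nu\Big(\sum c_jb_j\Big)=\min_j\ord_\nu c_j+O(k^{-l})
\end{equation}
uniformly in $c_j\in\cK$.
\end{proposition}

\begin{proof}
For $y=\sum c_jb_j\ne0$ put $o_l(y)=\min\ord_\nu c_j$. By \eqref{eq:level} and Lemma \ref{lem:rel}, the changes of basis between the levels $l$ and $l+1$ have small entries in both directions. So $o_l(y)$ tends to a limit $\ord_\nu y$ satisfying \eqref{eq:orth}. In bases of level $l$, the inclusion $W_D\subset W_{D+1}$ has a small matrix, and hence a small left inverse. So the limit does not depend on $D$. It is ultrametric and extends the given valuation of $W_0=\cK$.

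Let $y,y'\in W_D$ be nonzero. The level $l$ coordinates of $yy'$ in $W_{2D}$ are bilinear forms, with small coefficients, in those of $y$ and $y'$. Hence $\ord_\nu yy'\ge\ord_\nu y+\ord_\nu y'$.

By Lemma \ref{lem:reg}, $E\otimes_\cK\overline{\cK}$ has no zero divisors. By the Nullstellensatz, the ideal generated by our bilinear forms therefore contains all forms of some bidegree $(N,N)$. This property does not depend on the bases, so $N$ does not depend on $l$. By Cramer's rule, each monomial of bidegree $(N,N)$ is a combination of the bilinear forms whose multipliers have bidegree $(N-1,N-1)$ and small coefficients. Thus
\[
N\big(o_l(y)+o_l(y')\big)\ge(N-1)\big(o_l(y)+o_l(y')\big)+o_l(yy')-O(k^{-l}),
\]
which gives the reverse inequality.
\end{proof}

Let $\Sigma$ be a set of conjugates of $\alpha$ such that the $e_\beta$, $\beta\in\Sigma$, are distinct and
\[
\Omega_\Sigma=\{\nu\in X^*:\nu(e_\beta)>0\text{ for all }\beta\in\Sigma\}
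\]
is nonempty. These $e_\beta$ have equal norms, so no two are proportional. For $\nu\in\Omega_\Sigma$ and $\beta\in\Sigma$, the vector of series
\[
\widehat F_\beta=U_{\beta,l}\,F(t_{\beta,l})
\]
converges in the completion of $(E,\ord_\nu)$. By \eqref{eq:level} it does not depend on $l$. We call it a \emph{formal conjugate} of $F(\alpha)$. Let $\cA_\beta=K[\widehat F_\beta]=K[Z]/\mathfrak p_\beta$, where $Z=(Z_1,\dots,Z_d)$, and let $\cA$ be the ring generated by the $\cA_\beta$, $\beta\in\Sigma$.

\begin{proposition}\label{prop:conj}
\begin{enumerate}
\item The ideal $\mathfrak p_\beta$ does not depend on $\nu$. We have $\tau\mathfrak p_\beta=\mathfrak p_{\tau\beta}$ for $\tau\in G$, and $\mathfrak p_\alpha$ vanishes at $F(\alpha)$.
\item The ring $\cA$ is the tensor product of the $\cA_\beta$ over $K$, and $K$ is algebraically closed in its fraction field $\FF$.
\item Every nonzero element of $\cA$ has order $0$. Hence $\FF$ embeds in the residue field $\widetilde E_\nu$ of $(E,\ord_\nu)$.
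\end{enumerate}
\end{proposition}

\begin{proof}
Fix $D$. Let $Z^{[D]}$ be the column of monomials of degree at most $D$ in $Z$, and for a matrix $M$ define $M^{[D]}$ by $(MZ)^{[D]}=M^{[D]}Z^{[D]}$. Let $\Phi$ be a maximal $\Q(z)$-independent subvector of $F^{[D]}$, and write $F^{[D]}=R\Phi$. Then $\Phi(z)=A'(z)\Phi(z^k)$ with $A'$ invertible, and $A(z)^{[D]}R(z^k)=R(z)A'(z)$.

Identify a polynomial $P\in K[Z]$ of degree at most $D$ with its row of coefficients. For large $m$ put
\[
\kappa_{\beta,m}(P)=P\,U_m(\beta)^{[D]}R(\beta^{k^m}).
\]
Then $\kappa_{\beta,m+1}(P)=\kappa_{\beta,m}(P)A'(\beta^{k^m})$. So the kernel $N_\beta$ of $\kappa_{\beta,m}$ is the same for all large $m$. Clearly $\tau N_\beta=N_{\tau\beta}$ and $P(F(\alpha))=\kappa_{\alpha,m}(P)\Phi(\alpha^{k^m})$.

Now let $P$ be a polynomial in $|\Sigma|$ groups of variables, of degree at most $D$ in each. Its value at $(\widehat F_\beta)_{\beta\in\Sigma}$ is
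\begin{equation}\label{eq:value}
\kappa\cdot\bigotimes_{\beta\in\Sigma}\Phi(t_{\beta,l}),\qquad\text{where }\kappa=\Big(\big(\textstyle\bigotimes_\beta\kappa_{\beta,m_i-l}\big)(P)\Big)_i .
\end{equation}
Whether $\kappa=0$ does not depend on $l$. We shall prove that \eqref{eq:value} has order $0$ if $\kappa\ne0$. It follows that $N_\beta$ is the part of degree at most $D$ of $\mathfrak p_\beta$, and we obtain (1), (3) and the first half of (2). The kernels commute with enlarging $K$, so $\cA\otimes_K\Qb$ is a domain. This gives the second half of (2).

We claim that a nontrivial combination $\Theta$ of the entries of $\bigotimes\Phi(t_{\beta,l})$, with coefficients in $\cO$ supported within $O(k^{-l})$ of $0$, has a nonzero term $t^a$ with $\|a\|=O(k^{-l})$. We use induction on $|\Sigma|$, the empty case being trivial. Choose $\beta$ such that $e_\beta$ spans an extreme ray of the cone generated by all our vectors. Then neither $e_\beta$ nor $-e_\beta$ is in the cone $C$ generated by the others. Write $\Theta=\sum_j\Theta_j\Phi_j(t_{\beta,l})$. By induction some $\Theta_j$ has a nonzero term $t^a$ with $\|a\|=O(k^{-l})$. All $\Theta_j$ are supported within $O(k^{-l})$ of $C$. So their terms with exponents in $a+\Z e_\beta/k^l$ add up to $t^aP_j(t_{\beta,l})$, where the $P_j$ are Laurent polynomials with bounded exponents, not all zero. The series $\sum P_j\Phi_j$ is nonzero and lies in a fixed finite-dimensional space. Its order at $z=0$ is therefore bounded, which proves the claim.

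The entries of $\kappa$ have small coordinates in a basis $(b_j)$ of level $l$ of $W_{|\Sigma|D}$. After multiplication by a small common denominator, \eqref{eq:value} becomes $\sum\Theta^{(j)}b_j$, where the $\Theta^{(j)}$ are combinations as in the claim, not all trivial. By the claim and \eqref{eq:orth}, which passes to the completions, \eqref{eq:value} has order $O(k^{-l})$. Let $l\to\infty$.
\end{proof}

Suppose now that $\Sigma$ is the set of all conjugates of $\alpha$. By Proposition \ref{prop:conj}, $G$ acts on $\FF$, extending its action on $K$, with $\tau\widehat F_\beta=\widehat F_{\tau\beta}$. Let $w_1$ be a filtration of $\FF^n$ having an adapted basis in $\cA_\alpha^n$, and let $w_\tau$ be its image under $\tau$.

The degree and slope of a subquotient of $\FF^n$ will mean the averages over $\tau$ of those for $w_\tau$. The degree of subspaces takes finitely many values and satisfies $\deg(V+V')+\deg(V\cap V')\ge\deg V+\deg V'$. So there is a unique largest subspace $V$ of maximal slope $\gamma$. Every nonzero quotient of $V$ has slope at least $\gamma$, and every nonzero subspace of $\FF^n/V$ has slope less than $\gamma$. This remains true over any extension of $\FF$, because by uniqueness the corresponding subspace over an algebraically closed extension descends to $\FF$.

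\begin{proposition}\label{prop:ss}
If $n\le|\Sigma|$, then $V$ is defined over $\Q$.
\end{proposition}

\begin{proof}
By uniqueness, $V$ is $G$-stable. Shifting all weights, we may assume $\gamma=0$. Put $Q=\FF^n/V$. A $K$-derivation of $\FF$, applied to the coordinates, induces an $\FF$-linear map $V\to Q$. Let $\Psi_\beta$ be the space of maps induced by the derivations that kill $\cA_{\beta'}$ for all $\beta'\ne\beta$, and put $\Psi=\sum\Psi_\beta$. Such a derivation kills an adapted basis of $w_\tau$ when $\tau\alpha\ne\beta$. Hence
\begin{equation}\label{eq:filt}
\text{the maps in $\Psi_\beta$ do not decrease $w_\tau$ if $\tau\alpha\ne\beta$.}
\end{equation}
By Proposition \ref{prop:conj}(2), every $K$-derivation is a sum of derivations of this type. So if $\Psi=0$, the reduced echelon basis of $V$ is killed by all of them. Then $V$ is defined over $K$, and over $\Q$ since it is $G$-stable. We assume $\Psi\ne0$ and derive a contradiction in two steps.

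\emph{Step 1.} Let $V_0\ne V$ be the common kernel of $\Psi$, and let $Q_0=0$. As long as $V_{j-1}\ne V$, let $V_j\supsetneq V_{j-1}$ be the largest subspace of $V$ minimizing
\[
\rho_j=\dim(\Psi V_j/Q_{j-1})\big/\dim(V_j/V_{j-1}),
\]
and put $Q_j=\Psi V_j$, the span of the images. This is well defined because $\dim\Psi(\cdot)$ is submodular. All these spaces are $G$-stable, and $0<\rho_1<\dots<\rho_p$, where $V_p=V$. With $\rho_{p+1}^{-1}=0$, we have
\[
\sum_j\deg(V_j/V_{j-1})\ge0>\sum_j(\rho_j^{-1}-\rho_{j+1}^{-1})\deg Q_j=\sum_j\rho_j^{-1}\deg(Q_j/Q_{j-1}).
\]
So for some $j$ the slope of $V'=V_j/V_{j-1}$ exceeds that of $Q'=Q_j/Q_{j-1}$. By $G$-stability this is true for each $w_\tau$ separately. The induced maps $V'\to Q'$ satisfy \eqref{eq:filt}. By the minimality of $\rho_j$, every subspace $V''$ of $V'$ satisfies
\begin{equation}\label{eq:expand}
\dim\Psi V''/\dim Q'\ge\dim V''/\dim V'.
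\end{equation}

\emph{Step 2.} Choose positive reals $s_\beta$, $\beta\in\Sigma$, linearly independent over $\Q$. Consider the pairs of filtrations $w$ of $V'$ and $w'$ of $Q'$ such that
\begin{equation}\label{eq:lp}
w'(\psi y)\ge w(y)-s_\beta\qquad(\beta\in\Sigma,\ \psi\in\Psi_\beta,\ \psi y\ne0).
\end{equation}
The zero filtrations form such a pair. Let $\theta$ be the slope of $w$ minus the slope of $w'$. Applying \eqref{eq:expand} to the subspaces $\{w\ge c\}$, we get $\theta\le\max s_\beta$. In adapted bases, \eqref{eq:lp} is a system of linear inequalities for the weights, with one inequality for each position at which some matrix in $\Psi_\beta$ is nonzero. Only finitely many systems can occur. So $\theta$ attains its maximum at some pair $(w,w')$.

Together $w$ and $w'$ take at most $n$ values. Their differences span a $\Q$-vector space of dimension at most $n-1<|\Sigma|$. Hence some $s_\beta$ is not such a difference, and for this $\beta$ all inequalities \eqref{eq:lp} are strict. Choose $\tau$ with $\tau\alpha=\beta$, and choose bases of $V'$ and $Q'$ adapted both to $w,w'$ and to $w_\tau$. To the weight of each basis vector add $\varepsilon$ times its $w_\tau$-weight. By \eqref{eq:filt} the inequalities for $\beta'\ne\beta$ are preserved. So are those for $\beta$ if $\varepsilon>0$ is small. But $\theta$ increases, by Step 1. This is a contradiction.
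\end{proof}

\section{Rational approximation}

In this section we turn the preceding results into inequalities for integer points. The theorems are proved at the end. We start with a standard observation.

\begin{lemma}\label{lem:form}
The property $(S_n)$ implies $(S_j)$ and \eqref{eq:form} for all $j\le n$.
\end{lemma}

\begin{proof}
Given $n-1$ forms in $n-1$ variables, add the form $x_n$. A solution $\bx$ gives solutions $(\bx,x_n)$, with a smaller $\varepsilon$, for $|x_n|$ up to a small power of $\|\bx\|$. If $\bx$ is large, two of these lie in the same exceptional hyperplane, whose equation therefore does not involve $x_n$. This proves $(S_{n-1})$. For \eqref{eq:form}, apply $(S_j)$ to the forms $\sum x_i\xi_i,x_2,\dots,x_j$, and use induction on $j$ in each exceptional subspace.
\end{proof}

Let $\bx=(x_1,\dots,x_n)\in\LL^n$ be nonzero and represented by points of $\Z^n$. Let $r$ be the dimension of the $E$-vector space $\mathcal U=\sum Ex_j$. For $y\in\mathcal U$ put
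\[
\langle y\rangle_\nu=\sup\Big\{\min_j\ord_\nu\lambda_j:\ y=\sum\lambda_jx_j,\ \lambda_j\in E\Big\}.
\]
The $x_j$ generate a free module of rank $r$ over the valuation ring of $\ord_\nu$. Its reduction $Q_\nu$ is an $r$-dimensional quotient of $\widetilde E_\nu^n$. If $y_1,\dots,y_r$ reduce to a basis of $Q_\nu$, then $\langle\sum\lambda_jy_j\rangle_\nu=\min\ord_\nu\lambda_j$.

\begin{proposition}\label{prop:crit}
Let $\Omega\subset X^*$ be open and nonempty, and let $T\subset G$ be nonempty. Assume either that $T=G$, or that $\alpha$ has norm $\pm1$ and $\nu_T=\sum_{\tau\in T}\nu_\tau$ lies in $\Omega$. Let $c_1,\dots,c_n,\gamma$ be real numbers and $D_0$ an integer. Suppose that for infinitely many $l$ there are elements $y_{\tau,j}\in\mathcal U$ $(\tau\in T,\ 1\le j\le n)$ with the following properties as $l\to\infty$.
\begin{enumerate}
\item[(a)] Each $y_{\tau,j}$ is a $K$-linear combination of products $t^aMx_i$, where $M$ is a monomial of degree at most $D_0$ in $u_l$, and $\nu(a)\ge0$ for all $\nu\in\Omega$.
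\item[(b)] $v_\tau(y_{\tau,j})\ge c_j-o(1)$.
\item[(c)] For each $\nu\in\Omega$ there are sets $I_\tau(\nu)$ of $r$ indices such that
\[
\Big\langle\sum_{j\in I_\tau(\nu)}\lambda_jy_{\tau,j}\Big\rangle_\nu\le\min_j\ord_\nu\lambda_j+o(1)
\]
uniformly in $\lambda_j\in E$, and such that the mean of $c_j$ over all $\tau\in T$ and $j\in I_\tau(\nu)$ is at least $\gamma$.
\end{enumerate}
Then $\gamma\le0$.
\end{proposition}

\begin{proof}
Fix $\varepsilon>0$. Below, the constants in $O(\varepsilon)$ do not depend on $\varepsilon$, and $o(1)$ refers to $l\to\infty$ with $\varepsilon$ fixed.

\emph{Step 1: the choice of $\nu$.} Take $\nu_0\in\Omega$, with $\nu_0=\nu_T$ if $T\ne G$. Take an integer $J\ge1/\varepsilon$. Take $s>0$ so small that the points $\nu_0+s\sum_{\tau\in T}j_\tau\nu_\tau$, with integers $0\le j_\tau\le J$, lie in $\Omega$ and within $\varepsilon$ of $\nu_0$. Let $g_\tau(\nu)$ be the mean of $c_j$ over $I_\tau(\nu)$. Shifting $j_\tau$ by one changes the average of $g_\tau$ over the points with all indices less than $J$ by $O(1/J)$. So for each $l$ one of these points $\nu$ satisfies
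\begin{equation}\label{eq:grid}
\frac1{|T|}\sum_{\tau\in T}g_\tau(\nu+s\nu_\tau)\ge\gamma-O(\varepsilon).
\end{equation}

\emph{Step 2: the space $\cV$.} Express the $x_j$ in an $E$-basis of $\mathcal U$ and clear denominators. Since $\dim W_D$ is eventually a polynomial, we find $D$ with
\[
\dim_\cK\sum_jW_{D+D_0}x_j\le(1+\varepsilon)\,r\dim W_D .
\]
Let $w$ be the list of the products $Mx_j$, where $M$ is a monomial of degree at most $D+D_0$ in $u_l$. Let $\cB$ be the set of points of a $G$-stable lattice $\Lambda\subset X_\Q$ in a ball centred at $0$, and let $\cV$ be as in Lemma \ref{lem:sst}. Let $\cB'$ consist of those $a\in\cB$ for which $a+a'\in\cB$ for all exponents $a'$ occurring in (a). For each $l$ we take $\Lambda$ fine enough, and then the ball large enough, that
\begin{equation}\label{eq:dim}
\dim_K\cV\le(1+2\varepsilon)\,|\cB'|\,r\dim W_D .
\end{equation}
This is possible because, up to a common denominator, the $w_j$ have coordinates in $\cO$ in a $\cK$-basis of their span. We have $v(w)=v(\bx)+o(1)$ and $h(w)=h(\bx)+o(1)$. As $\bx$ is integral, $h(\bx)+\sum_{v\in S}n_vv(\bx)\le0$. So Lemma \ref{lem:sst} gives, for any bases $B_v$ of $\cV$,
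\begin{equation}\label{eq:upper}
\sum_{v\in S}n_v\bar v(B_v)\le o(1).
\end{equation}

\emph{Step 3: the bases.} Give $t^aw_j$ the label $a$. A basis of $\cV$ made of such elements will be called monomial. For a family $B$ of labelled elements, let $a(B)\in X$ be the mean label. For $\nu'\in X^*$, let $\phi_{\nu'}$ be the filtration of $\cV$ generated by the weights $\nu'(a)$. Choose a monomial basis $B_0$ for which $\nu(a(B_0))$ is the slope of $\phi_\nu$.

Fix $\tau\in T$ and put $\nu'=\nu+s\nu_\tau$. Let $(b_i)$ be a basis of level $l$ of $W_D$. Consider the elements
\begin{equation}\label{eq:new}
t^ab_iy_{\tau,j}\in\cV\qquad(a\in\cB',\ j\in I_\tau(\nu')),
\end{equation}
with label $a$, and let $\cV'$ be their span. By \eqref{eq:orth} we have $\phi_{\nu'}\le\langle\cdot\rangle_{\nu'}+o(1)$. By (c) and \eqref{eq:orth}, the $\phi_{\nu'}$-weight of a nontrivial $K$-linear combination of the elements \eqref{eq:new} is therefore at most $\min\nu'(a)+o(1)$, the minimum being over the labels that occur. So these elements are independent, and the degree of $\cV'$ is at most the sum of $\nu'(a)+o(1)$ over them.

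Complete them to a basis $B_\tau$ of $\cV$ by elements $t^aw_j$ whose weights $\nu'(a)$ add up to the degree of $\cV/\cV'$. Then $\nu'(a(B_\tau))+o(1)$ is at least the slope of $\phi_{\nu'}$, and so
\[
\nu'(a(B_\tau))\ge\nu'(a(B_0))-o(1).
\]
On the other hand, by (a), a member of $B_\tau$ with label $a$ has $\phi_\nu$-weight at least $\nu(a)$. Hence $\nu(a(B_\tau))\le\nu(a(B_0))$. Subtracting and dividing by $s$, we get
\[
\nu_\tau(a(B_\tau))\ge\nu_\tau(a(B_0))-o(1).
\]
By (b), $v_\tau$ is at least $\nu_\tau(a)+c_j-o(1)$ on the element \eqref{eq:new}. On the other members of $B_\tau$ it is at least $\nu_\tau(a)+v_\tau(\bx)-o(1)$, and by \eqref{eq:dim} their proportion is $O(\varepsilon)$. Thus
\begin{equation}\label{eq:lower}
\bar v_\tau(B_\tau)\ge\nu_\tau(a(B_0))+g_\tau(\nu+s\nu_\tau)-O(\varepsilon)-o(1).
\end{equation}
For a finite place $v$ and a monomial basis $B$, we have $\bar v(B)\ge\nu_v(a(B))-o(1)$.

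\emph{Step 4: conclusion.} If $T=G$, use $B_0$ at the finite places. The terms $\nu_v(a(B_0))$ cancel by \eqref{eq:prod}. So \eqref{eq:grid}, \eqref{eq:upper} and \eqref{eq:lower} give $\gamma\le O(\varepsilon)+o(1)$, and hence $\gamma\le0$.

In the other case $\sum e_\beta=0$, so $0$ is the only $G$-fixed point of $X$. The space $\cV$ is $G$-stable, and so is the convex hull $\Pi$ of the points $a(B)$ with $B$ monomial. Hence $0\in\Pi$ and $\nu(a(B_0))\ge0$. Given two monomial bases $B,B'$, Lemma \ref{lem:sst} with the better of the two at each place shows that $\|a(B)-a(B')\|\le h(w)$. So $a(B_0)$ is bounded, and $\nu_T(a(B_0))\ge-O(\varepsilon)$.

By \eqref{eq:grid} and \eqref{eq:lower}, some $\tau\in T$ has $\bar v_\tau(B_\tau)\ge\gamma-O(\varepsilon)-o(1)$. Use the conjugates of this basis at the archimedean places. At each finite place use a monomial basis with $\nu_v(a(B))\ge0$. Then \eqref{eq:upper} again gives $\gamma\le0$.
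\end{proof}

In each of the following proofs we start from points $\bx_i\in\Z^n$ with $\|\bx_i\|\to\infty$. We define $m_i$ by $k^{m_i}\le\log\|\bx_i\|<k^{m_i+1}$, and put $\bx=(\bx_i)$ and $H=\lim k^{-m_i}\log\|\bx_i\|\in[1,k]$. The field $K$ is taken to contain all algebraic coefficients that occur.

We also use the truncations
\[
\widehat F_{\beta,l}=U_{\beta,l}\,F_{<Nk^l}(t_{\beta,l}),
\]
where $F_{<Nk^l}$ is the part of $F$ of degree less than $Nk^l$, and $N$ is a large constant. They have two properties. First, if $\nu(e_\beta)>0$ and $l$ is large, then $\widehat F_{\beta,l}$ and $\widehat F_\beta$ have the same residue in $\widetilde E_\nu^d$. Secondly, if $\beta=\tau\alpha$, then $\tau^{-1}$ applied to the $i$-th term of $\widehat F_{\beta,l}$ differs from $F(\alpha)$ by at most $|\alpha|^{(N-1)k^{m_i}}$, for large $l$ and $i$.

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $n\le\delta(\alpha)$, and suppose that $(S_n)$ fails for $L_1,\dots,L_n$. Choose solutions $\bx_i$ such that every rational hyperplane contains only finitely many of them. There are real numbers $c_j'$ with positive sum such that
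\[
-\lim_ik^{-m_i}\log|L_j(\bx_i)|\ge c_j' .
\]
Clear denominators and apply Lemma \ref{lem:red}, replacing $\alpha$ by a power. We may thus assume that $(F,\alpha)$ is regular, that $\alpha$ has degree $\delta(\alpha)$, and that $L_j$ has the coefficient vector $\ell_j(F(\alpha))$ with $\ell_j\in K[Z]^n$. No quotient of two distinct conjugates of $\alpha$ is a root of unity, and the norm is still not $\pm1$. So we may take for $\Sigma$ the set of all conjugates.

By Proposition \ref{prop:conj}(1), the vectors $\ell_j(\widehat F_\alpha)$ form a basis of $\FF^n$. With the weights $c_j'$ they generate a filtration $w_1$. The subspace $V$ of maximal slope has slope $\gamma\ge\frac1n\sum c_j'>0$. By Proposition \ref{prop:ss} it has a basis $\mathbf a_1,\dots,\mathbf a_p\in\Z^n$. The vector $\bx'=(\mathbf a_s\cdot\bx)_s\in\LL^p$ is nonzero by the choice of the $\bx_i$.

Take a basis of $V$ adapted to $w_1$ and defined over the fraction field of $\cA_\alpha$, with weights $c_1,\dots,c_p$. After clearing denominators, its $j$-th vector can be written in the two ways
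\[
\sum_sY_{j,s}(\widehat F_\alpha)\,\mathbf a_s=\sum_{q:\,c_q'\ge c_j}P_{j,q}(\widehat F_\alpha)\,\ell_q(\widehat F_\alpha),\qquad Y_{j,s},P_{j,q}\in K[Z].
\]
By Proposition \ref{prop:conj}(1), this identity also holds with $F(\alpha)$ in place of $\widehat F_\alpha$. We apply Proposition \ref{prop:crit} to $\bx'$, with $T=G$, $\Omega=\Omega_\Sigma$ and
\[
y_{\tau,j}=\sum_s(\tau Y_{j,s})(\widehat F_{\tau\alpha,l})\,x_s' .
\]
Property (a) is clear. Property (b) follows, for $N$ large, from the identity at $F(\alpha)$ and the second property of the truncations.

For (c), let $\nu\in\Omega$. By Proposition \ref{prop:conj}(3), $Q_\nu$ is a nonzero quotient of $V\otimes_\FF\widetilde E_\nu$, so its slope is at least $\gamma$. For large $l$, the reductions of $y_{\tau,1},\dots,y_{\tau,p}$ are the images of a basis of $V$ adapted to $w_\tau$. So some $r$ of them form a basis of $Q_\nu$ whose weights $c_j$ add up to the degree of $Q_\nu$ for $w_\tau$. This gives (c). Hence $\gamma\le0$, a contradiction.

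Conversely, suppose that $(S_n)$ holds with $n>\delta=\delta(\alpha)$. Let $\eta$ be a power of $\alpha$ of degree $\delta$, and let $\kappa$ be a large power of $k$. The number $\xi=\sum_{j\ge0}\eta^{\kappa^j}$ lies in $\bM_{k,\alpha}$ and is transcendental by (A). The sum over $j\le m$ equals $(x_1+x_2\eta+\dots+x_\delta\eta^{\delta-1})/x_0$ with integers $|x_i|\le C^{\kappa^m}$, where $C$ depends only on $\eta$. The remainder is $O(|\eta|^{\kappa^{m+1}})$. For large $\kappa$ this contradicts \eqref{eq:form} for the $\delta+1$ numbers $\xi,1,\eta,\dots,\eta^{\delta-1}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:hankel}]
By Roth's theorem we may assume that $\xi=f(\alpha)$ is transcendental. Apply the first step of Lemma \ref{lem:red} with $F=(1,f)^t$ and replace $\alpha$ by a power. Then $(F,\alpha)$ is regular and $(1,\xi)^t=CF(\alpha)$ with $C\in\mathrm{GL}_2(K)$. Suppose that $|\xi-p_i/q_i|<q_i^{-\mu}$, where $\mu>1+\rho$ and $q_i\to\infty$. Put $\bx_i=(p_i,-q_i)$.

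Let $N_l=\lceil k^l\mu H/\log(1/|\alpha|)\rceil$. The pairs $(Q,P)\in\Q[z]^2$ with $Qf\equiv P\pmod{z^{N_l}}$ form a module of determinant $z^{N_l}$. A row-reduced basis $(Q_j,P_j)$, $j=1,2$, has degrees $d_1\le d_2$ with $d_1+d_2=N_l$. The congruence for $j=1$ gives a linear relation between the columns $1,\dots,d_1+1$ of the Hankel matrix. So $H_n(f)=0$ for $d_1+2\le n<N_l-d_1$. Hence $d_1\ge(1-o(1))N_l/(1+\rho)$. Along a subsequence of $l$, we therefore have $d_j/N_l\to\theta_j\le\rho/(1+\rho)$ for $j=1,2$.

With $t=t_{\tau\alpha,l}$, put
\[
y_{\tau,j}=t^{-d_j}\,\bx\,(\tau C)\,U_{\tau\alpha,l}\begin{pmatrix}Q_j(t)\\P_j(t)\end{pmatrix}.
\]
Take $T=G$, and let $\Omega$ be the nonempty set of those $\nu$ which are negative on all $e_\beta$. Then (a) holds. Since $(Q_j,P_j)^t=Q_jF+O(z^{N_l})$, property (b) holds with $c_j=(\mu(1-\theta_j)-1)H>0$.

For $\nu\in\Omega$, the matrix expressing $y_{\tau,1},y_{\tau,2}$ in terms of $\bx$ has entries of order at least $-o(1)$. Its determinant is a nonzero constant multiple of $\det U_{\tau\alpha,l}$, which has order $o(1)$. So the inverse matrix also has entries of order at least $-o(1)$. This gives the inequality in (c) if $r=2$. If $r=1$, it gives $\langle y_{\tau,j}\rangle_\nu\le o(1)$ for some $j$, as required. Thus (c) holds with $\gamma=\min c_j>0$, contrary to Proposition \ref{prop:crit}.
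\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:units}]
Suppose that $|\bx_i\cdot(\xi_1,\dots,\xi_n)|<\|\bx_i\|^{-(n-1)-\varepsilon}$ for distinct $\bx_i\in\Z^n$. The hypothesis on $\alpha$ passes to its powers, which all have the same degree. In particular the $e_\beta$ are distinct. By Lemma \ref{lem:red} we may assume that $(F,\alpha)$ is regular and $(\xi_j)=\ell(F(\alpha))$ with $\ell\in K[Z]^n$.

Let $\Sigma$ consist of $n$ conjugates of $\alpha$, no two of them reciprocal in the Salem case. Put $T=\{\tau:\tau\alpha\in\Sigma\}$. For $\beta\in\Sigma$, consider $\nu_\tau(e_\beta)=-\log|\tau^{-1}\beta|$. It is positive if $\tau\alpha=\beta$. In the Salem case it vanishes for the other $\tau\in T$. In the Pisot case it is negative for all other $\tau\in G$, its sum over $G$ is zero, and $T\ne G$. In both cases $\nu_T\in\Omega_\Sigma$.

Take $\Omega=\Omega_\Sigma$, $y_{\tau,1}=(\tau\ell)(\widehat F_{\tau\alpha,l})\cdot\bx$, and $y_{\tau,j}=x_j$ for $j\ge2$. Then (a) and (b) hold with $c_1=(n-1+\varepsilon)H$ and $c_j=-H$ for $j\ge2$.

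By Proposition \ref{prop:conj}(1), the entries of $\ell_\tau=(\tau\ell)(\widehat F_{\tau\alpha})$ are linearly independent over $K$. So the reductions of $y_{\tau,1},\dots,y_{\tau,n}$ span $Q_\nu$. By Proposition \ref{prop:conj}(2), any $n$ vectors $\ell_\tau$ with distinct $\tau\alpha\in\Sigma$ have a nonzero determinant. Hence, for at least $r$ elements $\beta\in\Sigma$, every $\ell_\tau$ with $\tau\alpha=\beta$ has a nonzero image in $Q_\nu$. For these $\tau$ we can choose $I_\tau(\nu)$ to contain $1$. So (c) holds with
\[
\gamma=-H+\frac rn\cdot\frac{(n+\varepsilon)H}{r}=\frac{\varepsilon H}{n}>0,
\]
contrary to Proposition \ref{prop:crit}.
\end{proof}

\end{document}
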